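\documentclass[11pt]{article}
\usepackage[a4paper, margin=3.3cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\res}{res}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
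\newtheorem{prop}[defi]{Proposition}
\newtheorem{prob}[defi]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}

\begin{document}
\title{On Abel's Problem about Logarithmic Integrals\\ modulo Chebotarev Sets of Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the algebraic functions $a$ over $\Qb$ for which $y'=ay$ is solvable modulo all primes of some Chebotarev set. This happens exactly when $a\,dx$ is a linear combination of logarithmic differentials and of differentials of one explicit further type, caused by complex multiplication. If the residues of $a\,dx$ are rational, the solutions are then algebraic. Hence, for rational local exponents, Grothendieck's $p$-curvature conjecture in order one needs only the primes of a single arithmetic progression. For equations of any order with solvable Galois group, two opposite progressions suffice and one does not. The main tool is an analogue of W\"ustholz's analytic subgroup theorem for $p$-th powers of invariant vector fields.
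\end{abstract}

\section{Introduction}\label{sec:intro}
Abel's problem on logarithmic integrals concerns the equation
\begin{equation}\label{eq:abel}
y'=ay,
\end{equation}
where $a$ is an algebraic function of $x$. When are its solutions algebraic? More generally, when is $\int a\,dx$ a linear combination of logarithms of algebraic functions? Risch \cite{Ris70} answered this by an algorithm. Another approach is to reduce modulo primes. F\"urnsinn, Hauser and Kawanoue \cite{FHK24} showed that in characteristic $p$ a regular equation \eqref{eq:abel} always has a solution with algebraic projections, once infinitely many formal logarithms are adjoined. Whether there is a solution without them is decided by the $p$-curvature, and Grothendieck's conjecture predicts that the $p$-curvatures govern the equation in characteristic $0$.

Let $\eta=a\,dx$, viewed as a rational differential on a smooth projective curve $X$ over a number field $K$. We call \eqref{eq:abel} \emph{solvable modulo} a prime $\fp$ of $K$ if the reduction of $\eta$ equals $\dlog y=dy/y$ for a rational function $y$ on the reduction of $X$. D.~V. and G.~V.~Chudnovsky \cite{CC85} proved that solvability modulo almost all primes forces the solutions to be algebraic. Andr\'e \cite{And04} and Bost \cite{Bos01} extended this to equations with solvable differential Galois group.

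These proofs use most of the primes. Following Gasbarri and Herblot, Tang \cite{Tan18} showed that Bost's theorem on commutative groups needs only the primes above a set of rational primes of density one. She also notes that, a few cases aside, no version of it is available for the relative Frobenius maps of a number field. For rational $a$, on the other hand, Chebotarev's theorem gives complete information. For instance, $y'=\sqrt2\,y/x$ is solvable exactly above the odd primes $p\equiv\pm1\bmod 8$.

\begin{prob}\label{prob:main}
For which algebraic functions $a$ is $y'=ay$ solvable modulo all primes of an arithmetic progression or, more generally, of a Chebotarev set?
\end{prob}

Throughout, number fields are subfields of $\C$ that are Galois over $\Q$, and $p$ is the residue characteristic of $\fp$. For a set $P$ of primes of $K$ put
\[
\nu_P(R)=\sum_{\fp\in P,\ p\le R}\frac{[K_\fp:\Q_p]}{[K:\Q]}\,\frac{\log p}{p},\qquad
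\delta(P)=\liminf_{R\to\infty}\frac{\nu_P(R)}{\log R}.
\]
We call $P$ \emph{negligible} if $\delta(P)=0$. For $\tau\in\Gal(K/\Q)$, the \emph{Chebotarev set} $P_\tau$ consists of the unramified primes with Frobenius element $\tau$. It has $\delta(P_\tau)=1/[K:\Q]$.

We call $\eta$ \emph{logarithmic} if $\eta=\sum c_k\dlog u_k$ with $c_k\in\Qb$ and $u_k\in\Qb(X)^\times$. One might expect these differentials to be the answer to Problem~\ref{prob:main}. But for
\[
a=\frac{x}{(x^2-4)\sqrt{x^3-x}}
\]
the equation is solvable modulo all large $p\equiv1\bmod 24$, although $a\,dx$ is not logarithmic (Proposition~\ref{prop:example}). The correct class is the following.

\begin{defi}\label{def:quasi}
The differential $\eta$ is \emph{quasi-logarithmic} if
\[
\eta=\sum_k c_k\,g_k^*\omega ,
\]
where $c_k\in\Qb$, the $g_k$ are rational maps from $X$ to a semiabelian variety $G$ over $\Qb$, $\omega$ is an invariant $1$-form on $G$, and $\sum_k c_k\,g_k^*\xi=0$ for every invariant $1$-form $\xi$ pulled back from the abelian quotient of $G$.
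\end{defi}

Logarithmic differentials are the case $G=\Gm$. Taking products of groups, one sees that sums of quasi-logarithmic differentials are quasi-logarithmic.

\begin{thm}\label{thm:main}
For a rational differential $\eta=a\,dx$ on a curve over $\Qb$, the following are equivalent.
\begin{enumerate}[(i)]
\item There is a Chebotarev set $P_\tau$ such that \eqref{eq:abel} is solvable modulo all $\fp\in P_\tau$ outside a negligible set.
\item There is a number field $K$ such that \eqref{eq:abel} is solvable modulo almost all primes of $K$ of degree one.
\item The differential $\eta$ is quasi-logarithmic.
\end{enumerate}
\end{thm}

In two situations the conclusion takes the classical form.

\begin{thm}\label{thm:classical}
Assume that these conditions hold.
\begin{enumerate}[(i)]
\item If the residues of $\eta$ are rational, the solutions of \eqref{eq:abel} are algebraic.
\item If the endomorphism algebra of each simple factor of the Jacobian of $X$ over $\Qb$ has totally real center, then $\eta$ is logarithmic.
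\end{enumerate}
\end{thm}

For equations of higher order we need two Chebotarev sets. Let $\rho\in\Gal(K/\Q)$ denote complex conjugation.

\begin{thm}\label{thm:solvable}
Let $L\in K(x)[\partial]$ be a Fuchsian operator with rational local exponents whose differential Galois group over $\Qb(x)$ has solvable identity component. Let $\tau\in\Gal(K/\Q)$. If the $p$-curvature of $L$ vanishes for all $\fp\in P_\tau\cup P_{\tau\rho}$ outside a negligible set, then all solutions of $Ly=0$ are algebraic.
\end{thm}

So for equations over $\Q$ with rational exponents, the primes $p\equiv r\bmod q$ suffice in order one, and the primes $p\equiv\pm r\bmod q$ suffice in the solvable case. Here $r$ and $q$ are arbitrary coprime integers. In the solvable case one progression is not enough (Example~\ref{ex:second}).

All three theorems rest on a statement about a single entry of the $p$-curvature. For an invariant vector field $v$ on an algebraic group over $K$, write $v^{[p]}$ for the $p$-th power of its reduction modulo $\fp$.

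\begin{thm}\label{thm:subgroup}
Let $G$ be a connected commutative algebraic group of dimension $n$ over $K$. Let $\omega$ be an invariant $1$-form, and let $N$ be the largest connected algebraic subgroup on which $\omega$ vanishes. Let $v\in\Lie G$ satisfy $\omega(v)=0$ and $v\notin\Lie N$. Then the set $P$ of primes with $\omega(v^{[p]})\not\equiv0\bmod\fp$ satisfies
\[
\nu_P(R)\ \ge\ \frac1{2n}\log R-O(\log\log R).
\]
\end{thm}

Bost \cite{Bos01} proved that a subspace $W\subseteq\Lie G$ which is stable under $p$-th powers for almost all $\fp$ is the Lie algebra of an algebraic subgroup. This follows from Theorem~\ref{thm:subgroup} by letting $v$ run through $W$ and $\omega$ through its annihilator. Our hypothesis involves only one vector, as in W\"ustholz's analytic subgroup theorem \cite{Wus89b}, and this is what allows us to isolate a Chebotarev set. The proof combines the Chudnovskys' use of $p$-curvature with an extrapolation in the manner of Baker. The zero estimate follows the method of W\"ustholz \cite{Wus89a} and Philippon \cite{Phi86}. The passage to Chebotarev sets is reminiscent of the use of conjugates by Bertrand and Masser \cite{BM80}.

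\paragraph{Structure of the paper.}
Section~\ref{sec:cartier} recalls Cartier's operator and generalized Jacobians, and proves that quasi-logarithmic differentials satisfy (ii) of Theorem~\ref{thm:main}. Section~\ref{sec:example} treats the example above. Theorem~\ref{thm:subgroup} is proved in Section~\ref{sec:subgroup}, and Theorems~\ref{thm:main} and~\ref{thm:classical} in Section~\ref{sec:order1}. Section~\ref{sec:solvable} deals with solvable equations and ends with open problems.

\section{On Cartier's Operator and Invariant Differentials}\label{sec:cartier}
All objects over $K$ are reduced modulo almost all primes by spreading out. If $K'\supseteq K$, the set of primes of $K'$ above $P$ has the same function $\nu$ as $P$. If $\tau'$ extends $\tau$, the primes of $P_{\tau'}$ lie above primes of $P_\tau$. So the hypotheses of our theorems persist when $K$ is enlarged, and we will enlarge it freely.

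We use the following facts about Cartier's operator $\Car$ on the closed $1$-forms of a smooth variety over a perfect field of characteristic $p$; see \cite[\S5, \S7]{Kat70}. It is additive and $p^{-1}$-linear, and it commutes with pull-backs. A rational differential $\eta$ on a curve is exact if and only if $\Car\eta=0$, and is of the form $\dlog y$ if and only if $\Car\eta=\eta$. A linear differential system has a basis of rational solutions if and only if its $p$-curvature vanishes. On a commutative algebraic group, $\Car$ preserves the invariant forms, and
\begin{equation}\label{eq:cartier}
(\Car\omega)(v)^p=\omega(v^{[p]})
\end{equation}
for invariant $\omega$ and $v$.

We also use Rosenlicht's theory \cite[Ch.~V]{Ser59}. Let $\fm$ be the polar divisor of $\eta$ and $\Sigma$ its support. Assume that the points of $\Sigma$, and one further point of $X$, are $K$-rational. The generalized Jacobian $G$ of $\fm$ is an extension of the Jacobian $J$ of $X$ by the product of a vector group and the split torus $T=\Gm^\Sigma/\Gm$ (with $T=1$ if $\Sigma$ is empty). The vector group is trivial if $\eta$ has only simple poles. There is a morphism $j\colon X\setminus\Sigma\to G$ such that $j^*$ identifies the invariant $1$-forms on $G$ with $H^0(X,\Omega^1(\fm))$. In particular
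\[
\eta=j^*\omega
\]
for a unique invariant form $\omega$. Its restriction to $T$ is $\pm\sum_{Q\in\Sigma}\res_Q(\eta)\dlog t_Q$.

\begin{lem}\label{lem:translate}
Let $\epsilon\in\{0,1\}$. For almost all $\fp$, the equality $\Car\eta=\epsilon\eta$ modulo $\fp$ implies $\omega(v^{[p]})=\epsilon\,\omega(v)^p$ for all invariant vector fields $v$.
\end{lem}
\begin{proof}
For almost all $\fp$, the map $j^*$ remains injective on invariant forms. Thus $\Car\omega=\epsilon\omega$, and \eqref{eq:cartier} applies.
\end{proof}

\begin{prop}\label{prop:easy}
If $\eta$ is quasi-logarithmic, then condition (ii) of Theorem~\ref{thm:main} holds.
\end{prop}
\begin{proof}
Let $G$, $\omega$, $g_k$, $c_k$ be as in Definition~\ref{def:quasi}. Choose $K$ such that they are defined over $K$ and the maximal torus of $G$ is split. Let $\fp$ be a large prime of degree one, so that $\Car$ is linear over its residue field $\F_p$. The restriction of $\omega$ to the torus is an $\F_p$-linear combination of forms $\dlog t$, and is therefore fixed by $\Car$. So $\xi=\Car\omega-\omega$ comes from the abelian quotient, and
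\[
\Car\eta-\eta=\sum_k c_k\,g_k^*\xi=0.\qedhere
\]
\end{proof}

\section{An Elliptic Differential Equation}\label{sec:example}
Let $E$ be the curve $w^2=x^3-x$, with the automorphism $\varphi(x,w)=(-x,iw)$. We have $\varphi^*(dx/w)=i\,dx/w$.

\begin{prop}\label{prop:example}
The differential $\eta=x\,dx/((x^2-4)w)$ is quasi-logarithmic and not logarithmic. The equation $dy=y\eta$ is solvable modulo all large primes $p\equiv1,5\bmod24$.
\end{prop}
\begin{proof}
Let $Q=(2,\sqrt6)$. The form $\theta=dx/((x-2)w)$ has simple poles at $\pm Q$ and no others, so $\theta=j^*\omega$ for a semiabelian generalized Jacobian. One computes
\[
\eta=\tfrac i2(\varphi^*\theta-i\theta).
\]
As $\varphi^*-i$ annihilates $dx/w$, the form $\eta$ is quasi-logarithmic.

The residues of $\eta$ are $\pm1/(2\sqrt6)$ at $\pm Q$ and $\pm1/(2i\sqrt6)$ at $\pm\varphi(Q)$. So the image of its residue divisor in $E(\Qb)\otimes_\Z\Qb$ is
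\[
Q\otimes\frac1{\sqrt6}+\varphi(Q)\otimes\frac1{i\sqrt6}.
\]
This is non-zero, because the two scalars are linearly independent over $\Q$ and $Q$ has infinite order. (It corresponds to the point $(12,36)$ on the congruent number curve $w^2=x^3-36x$.) For a logarithmic differential the image would vanish.

If $p\equiv1,5\bmod24$, then $i$ and all residues lie in $\F_p$, so $\Car\eta-\eta$ is regular. Like $\eta$, it is multiplied by $-i$ under $\varphi^*$. Hence it is zero.
\end{proof}

\begin{rem}
Masser and Zannier \cite{MZ20} met the differentials $x\,dx/((x^2-t^2)w)$ in a different context. They have elementary integrals for infinitely many $t$ but not for generic $t$, and are examples of what is there called an elusive differential.
\end{rem}

\begin{ex}\label{ex:second}
The forms $dx/w$ and $x\,dx/w$ are eigenforms of $\varphi^*$ with eigenvalues $i$ and $-i$, and their images under $\Car$ are regular. Comparing eigenvalues, $dx/w$ is exact modulo large $p\equiv3\bmod4$, and $x\,dx/w$ is exact modulo large $p\equiv1\bmod4$. Neither is exact in characteristic $0$. For $b=1/w$ or $b=x/w$, the equation
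\[
y''=\frac{b'}{b}\,y'
\]
has coefficients in $\Q(x)$, rational exponents, solvable Galois group and the transcendental solution $\int b\,dx$. Its $p$-curvature vanishes for all large primes of one progression modulo $4$.
\end{ex}

\section{The $p$-th Powers of Invariant Vector Fields}\label{sec:subgroup}
In this section we prove Theorem~\ref{thm:subgroup}. Passing to $G/N$ does not change $\omega(v^{[p]})$ and does not increase $n$. So we assume $N=0$. Then $v\ne0$ and $n\ge2$. Choose a basis
\[
\partial_1=v,\ \partial_2,\ldots,\partial_{n-1}
\]
of $\ker\omega$. These derivations commute. For $a\in\N^{n-1}$ and a real number $\mu\ge1$ we write
\[
\partial^a=\partial_1^{a_1}\cdots\partial_{n-1}^{a_{n-1}},\qquad |a|'=a_2+\cdots+a_{n-1},\qquad \|a\|=a_1+\mu|a|',
\]
and call $\|a\|$ the \emph{weight} of $a$.

By Serre \cite{Ser79}, after enlarging $K$ there is an embedding $G\subseteq\mathbb P^\ell$ with the following property. For each $\sigma\colon K\to\C$, the exponential map of $G^\sigma(\C)$ is given by entire functions $\theta_0,\ldots,\theta_\ell$ without common zero such that
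\begin{equation}\label{eq:growth}
\log|\theta_k(z)|\le O(1+|z|^2).
\end{equation}
We may assume that the origin is $(1:0:\cdots:0)$ and that $\theta_0(0)=1$. Let $x_1,\ldots,x_\ell$ be the affine coordinates centered at the origin. We begin with a zero estimate.

\begin{lem}\label{lem:zero}
There is a constant $c$, depending only on the embedded group $G$, with the following property. Let $D,S,\mu\ge1$, and let $F$ be a polynomial of degree at most $D$ in $x_1,\ldots,x_\ell$ which is not zero on $G$. If $\partial^aF(0)=0$ whenever $\|a\|\le\mu S$, then
\[
S\le cD\qquad\text{or}\qquad \mu S^{n-1}\le cD^n.
\]
\end{lem}
\begin{proof}
We work over $\Qb$. Near $(0,0)$ the group law is given by $x_k(x+x')=A_k(x,x')/A_0(x,x')$, with polynomials $A_k$ of degree at most $c_0$ in $x$ and $A_0(0,0)\neq0$. Let $U$ be an affine neighborhood of $0$ such that these formulas hold near $U\times\{0\}$ and $A_0(x,0)$ is invertible on $U$.

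For $0\le k\le n$, let $I_k\subseteq\cO(U)$ be the ideal generated by the $\partial^aF$ with $\|a\|\le k\mu S/n$. Applying $\partial^a$ in the variable $x'$ to $A_0(x,x')^DF(x+x')$ and setting $x'=0$ gives a polynomial of degree at most $c_0D$ in $x$. By Leibniz's rule these polynomials, for the same range of $a$, also generate $I_k$.

The zero sets of $I_0,\ldots,I_n$ form a decreasing chain of proper subsets of $U$ containing $0$. Their dimensions at $0$ lie in $\{0,\ldots,n-1\}$. So for some $k$ the zero sets of $I_k$ and $I_{k+1}$ have a common irreducible component $V$ through $0$. Let $q\geq 1$ be its codimension and $(\cO,\fm)$ the local ring of $G$ along $V$. Then
\begin{equation}\label{eq:inm}
\partial^aI_k\subseteq\fm\qquad\text{for }\|a\|\le\mu S/n.
\end{equation}
Take $q$ general linear combinations of the polynomial generators of $I_k$. They cut out $V$ as a proper component, so B\'ezout's inequality \cite[\S12.3]{Ful98} gives
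\begin{equation}\label{eq:bezout}
\operatorname{length}(\cO/I_k\cO)\le\deg(\overline G)\,(c_0D)^q.
\end{equation}

For a lower bound, let $\mathcal J\subseteq\{1,\ldots,n-1\}$ be such that the $\partial_s$, $s\in\mathcal J$, are linearly independent modulo the tangent space of $V$ at a general point. There are $u_s\in\fm$ with $\partial_su_{s'}\equiv\delta_{ss'}\bmod\fm$ for $s,s'\in\mathcal J$. List the multi-indices $a$ supported on $\mathcal J$ with $\|a\|\le\mu S/n$ by increasing total degree. For each $h$, the elements $f\in\cO$ with $\partial^af\in\fm$ for the first $h$ multi-indices form an ideal, which contains $I_k$ by \eqref{eq:inm}. These ideals decrease strictly: $\partial^{a'}u^a\in\fm$ for all $a'$ listed before $a$, while $\partial^au^a\equiv a!\not\equiv0$. Hence the length in \eqref{eq:bezout} is at least the number of these multi-indices. They include all $a$ supported on $\mathcal J$ with $a_1\le\mu S/n^2$ and $a_s\le S/n^2$ for $s\ge2$.

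If $V=\{0\}$, take $\mathcal J=\{1,\ldots,n-1\}$. We get $\mu(S/n^2)^{n-1}\le\deg(\overline G)(c_0D)^n$, which is the second alternative.

Let $\dim V>0$. For large $r$, the sum map $V^r\to G$ is dominant onto a non-zero connected subgroup, and it pulls $\omega$ back to $\sum_s\pr_s^*(\omega|_V)$. As $N=0$, the form $\omega$ does not vanish on $V$. So at a general point of $V$, its tangent space and $\ker\omega$ together span the tangent space of $G$, and we can choose $\mathcal J$ with $q$ elements. This gives $(S/n^2)^q\le\deg(\overline G)(c_0D)^q$, which is the first alternative.
\end{proof}

Fix an affine neighborhood of $0$ in $G$ on which $x_1,\ldots,x_\ell$ are regular. Complete them to a system of generators $x_1,\ldots,x_{\ell'}$ of its coordinate ring, all vanishing at $0$. Choose an integer $b\ge1$ such that all $b\,\partial_sx_k$ lie in $\cO_K[x_1,\ldots,x_{\ell'}]$. The next lemma is the only place where the $p$-th powers enter.

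\begin{lem}\label{lem:padic}
For almost all $\fp\notin P$ the following holds. Let $1\le\mu<p$, let $F\in\cO_K[x_1,\ldots,x_\ell]$, and let $a$ be such that $\partial^{a'}F(0)=0$ whenever $\|a'\|<\|a\|$. Then $\partial^aF(0)$ is divisible by $\fp^{\lfloor a_1/p\rfloor}$.
\end{lem}
\begin{proof}
Let $\cO_\fp$ be the local ring of $\fp$. For almost all $\fp$, the prime $p$ is a uniformizer of $\cO_\fp$. Moreover $\Lambda=\cO_\fp[x_1,\ldots,x_{\ell'}]$ is the coordinate ring of an open subset of a smooth model of $G$, and $\partial_1,\ldots,\partial_{n-1}$ reduce to a basis of the kernel of $\omega$ modulo $\fp$.

If $\fp\notin P$, then $v^{[p]}$ is therefore the reduction of some $\cO_\fp$-linear combination $w$ of $\partial_1,\ldots,\partial_{n-1}$. This says that the differential operator
\[
\Delta=\frac{\partial_1^p-w}{p}
\]
maps $\Lambda$ into itself. Let $m=\lfloor a_1/p\rfloor$. Since $\mu<p$, each term of $w$ has smaller weight than $\partial_1^p$. So
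\[
\Delta^m\,\partial_1^{a_1-mp}\partial_2^{a_2}\cdots\partial_{n-1}^{a_{n-1}}=p^{-m}\partial^a+(\text{terms of smaller weight}).
\]
Applying this to $F$ and evaluating at $0$ gives $p^{-m}\partial^aF(0)\in\cO_\fp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subgroup}]
Let $R$ be a large integer and put
\[
\lambda=\log R,\qquad S=R/\lambda,\qquad \mu=\lambda^{n+1},\qquad D=\big\lceil(\lambda R^{n-1})^{1/n}\big\rceil .
\]
The implied constants below do not depend on $R$.

We look for a polynomial $F$ of degree at most $D$ with integer coefficients, in $n$ algebraically independent functions among $x_1,\ldots,x_\ell$, such that
\begin{equation}\label{eq:siegel}
\partial^aF(0)=0\qquad\text{for }a_1\le R,\ |a|'\le S.
\end{equation}
There are at least $\lambda R^{n-1}/n!$ unknowns and $O(R^{n-1})$ equations. After multiplication by $b^{a_1+|a|'}$, the coefficients of the equations are algebraic integers, all of whose conjugates are at most $\exp(O(R\lambda))$ in absolute value. Siegel's lemma yields a solution $F\ne0$ with coefficients bounded by $\exp(O(R))$.

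Both $S/D$ and $\mu S^{n-1}/D^n$ tend to infinity with $R$. By Lemma~\ref{lem:zero} there is an $a$ with $\|a\|\le\mu S$ and
\[
\gamma=\partial^aF(0)\ne0 .
\]
Choose $a$ of minimal weight, and write $h=a_1$. Then $|a|'\le S$, so \eqref{eq:siegel} gives
\[
R<h\le\mu S=R\lambda^n.
\]
We estimate the norm of the non-zero algebraic integer $\gamma'=b^{h+|a|'}\gamma$ in two ways.

For $\sigma\colon K\to\C$, consider the entire function $\Phi=\theta_0^D\cdot(F\circ\exp)$ on $\ker\omega\otimes_\sigma\C$, in the coordinates $z_1,\ldots,z_{n-1}$ given by the basis $\partial_1,\ldots,\partial_{n-1}$. By Leibniz's rule and the minimality of $a$, we have $\partial^a\Phi(0)=\sigma(\gamma)$. On the set $|z_1|=\sqrt{h/D}$, $|z_2|=\cdots=|z_{n-1}|=1$, the bound \eqref{eq:growth} gives $\log|\Phi|\le O(h)$. Also $\log a!\le h\log h+S\log S\le h\log h+R$. By Cauchy's inequality,
\begin{equation}\label{eq:upper}
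\log|\sigma(\gamma')|\le h\log h-\frac h2\log\frac hD+O(h)\le h\Big(\log h-\frac{\lambda}{2n}+O(\log\lambda)\Big).
\end{equation}

On the other hand, for large $R$, Lemma~\ref{lem:padic} applies to all $\fp\notin P$ with $p>\mu$. With the estimates of Chebyshev and Mertens it gives
\begin{equation}\label{eq:lower}
\begin{split}
\frac{\log|N_{K/\Q}(\gamma')|}{[K:\Q]}&\ge\sum_{\fp\notin P,\ \mu<p\le h}\frac{[K_\fp:\Q_p]}{[K:\Q]}\Big\lfloor\frac hp\Big\rfloor\log p\\
&\ge h\big(\log h-\log\mu-\nu_P(h)-O(1)\big).
\end{split}
\end{equation}
Comparing \eqref{eq:upper} and \eqref{eq:lower}, we find $\nu_P(h)\ge\lambda/(2n)-O(\log\lambda)$. Finally, $\nu_P(h)-\nu_P(R)\le\log(h/R)+O(1)=O(\log\lambda)$.
\end{proof}

\begin{rem}
The constant $1/(2n)$ is optimal. Let $G$ be a simple abelian variety of dimension $n\ge2$ with complex multiplication. Let $v$ and $\omega$ be eigenvectors for two different embeddings $\sigma_1,\sigma_2$ of the CM field. Then $\omega(v^{[p]})$ vanishes unless the Frobenius element of $\fp$ carries $\sigma_1$ to $\sigma_2$, and these primes have density $1/(2n)$.
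\end{rem}

\section{Logarithmic Integrals and Algebraicity for Equations of Order 1}\label{sec:order1}
We first transfer Theorem~\ref{thm:subgroup} to a Chebotarev set. Let $d=[K:\Q]$ and $K=\Q(\alpha)$ with $\alpha$ integral. For $\tau\in\Gal(K/\Q)$ define $\beta^\tau_0,\ldots,\beta^\tau_{d-1}\in K$ by Lagrange interpolation:
\begin{equation}\label{eq:lagrange}
\sum_{i=0}^{d-1}\beta_i^\tau\,\sigma(\alpha)^i=\begin{cases}1&\text{if }\sigma=\tau,\\0&\text{otherwise,}\end{cases}\qquad \sigma\in\Gal(K/\Q).
\end{equation}
Conjugating these relations shows that the matrix $(\sigma(\beta_i^\tau))_{\sigma,i}$ is invertible. So the $\beta_i^\tau$, like the $\alpha^i$, form a basis of $K$ over $\Q$. For a commutative group $G$, an invariant vector field $v$ and an invariant form $\omega$, we define on $G^d$
\[
\iota(v)=(v,\alpha v,\ldots,\alpha^{d-1}v),\qquad \omega_\tau=\sum_{i=0}^{d-1}\beta_i^\tau\,\pr_i^*\omega .
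\]

\begin{prop}\label{prop:cheb}
Let $G$ be connected of dimension $n$, and let $\omega(v)=0$. Assume that the set of $\fp\in P_\tau$ with $\omega(v^{[p]})\not\equiv0$ has $\delta<1/(2nd)$. Then $\iota(v)$ is tangent to the largest connected subgroup of $G^d$ on which $\omega_\tau$ vanishes.
\end{prop}
\begin{proof}
Clearly $\omega_\tau(\iota(v))=0$. If $\fp$ is large and has Frobenius element $\sigma$, then
\[
\omega_\tau\big(\iota(v)^{[p]}\big)\equiv\sum_i\beta_i^\tau\alpha^{ip}\,\omega(v^{[p]})\equiv\Big(\sum_i\beta_i^\tau\sigma(\alpha)^i\Big)\omega(v^{[p]}).
\]
By \eqref{eq:lagrange} this vanishes for $\sigma\ne\tau$ and equals $\omega(v^{[p]})$ for $\sigma=\tau$. Now apply Theorem~\ref{thm:subgroup} to $G^d$.
\end{proof}

We return to the differential $\eta$ and assume condition (i) of Theorem~\ref{thm:main}. A pole of order at least $2$ survives modulo almost all primes, while $\dlog y$ has only simple poles. So $\eta$ has only simple poles. As in Section~\ref{sec:cartier}, we write $\eta=j^*\omega$ with $\omega$ invariant on the semiabelian variety $G$, an extension of $J$ by $T$. Let $\pi\colon G^d\to J^d$ be the projection.

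\begin{prop}\label{prop:key}
There are an abelian subvariety $B\subseteq J^d$, a character $\chi$ of $H=\pi^{-1}(B)$ and an integer $m\ge1$ such that $\iota(\Lie G)\subseteq\Lie H$ and
\begin{equation}\label{eq:key}
m\,\omega=\iota^*\dlog\chi .
\end{equation}
\end{prop}
\begin{proof}
On $G\times\Gm$ consider the form $\widetilde\omega=\omega-\dlog t$ and, for $v\in\Lie G$, the vector field $\widetilde v=(v,\omega(v)\,t\partial_t)$. Then $\widetilde\omega(\widetilde v)=0$ and
\[
\widetilde\omega(\widetilde v^{[p]})=\omega(v^{[p]})-\omega(v)^p .
\]
By Lemma~\ref{lem:translate}, this vanishes for almost all $\fp$ modulo which \eqref{eq:abel} is solvable. Let $N\subseteq G^d\times\Gm^d$ be the largest connected subgroup on which $\widetilde\omega_\tau$ vanishes. Proposition~\ref{prop:cheb} gives $\iota(\widetilde v)\in\Lie N$ for all $v$.

The form $\sum\beta_i^\tau\dlog t_i$ vanishes on $N\cap\Gm^d$. The Lie algebra of a subtorus is spanned by rational vectors, and the $\beta_i^\tau$ are linearly independent over $\Q$. So $N\cap\Gm^d$ is finite, say of order $m$. Let $H$ be the image of $N$ in $G^d$. Then $\iota(\Lie G)\subseteq\Lie H$, and $t_0^m$ descends to a character $\chi$ of $H$. Evaluating $\dlog t_0$ on $\iota(\widetilde v)$ gives \eqref{eq:key}.

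The Lie algebra of $H\cap T^d$ is spanned by cocharacters and contains $\iota(\Lie T)$. As the $\alpha^i$ are linearly independent over $\Q$, it is all of $\Lie T^d$. Thus $T^d\subseteq H$, and $H=\pi^{-1}(B)$ for $B=\pi(H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:easy} shows that (iii) implies (ii). Condition (ii) implies (i) with $\tau=1$. Assume (i), and keep the notation of Proposition~\ref{prop:key}.

Let $\vartheta$ be an invariant form on $G^d$ whose restriction to $H$ is $\frac1m\dlog\chi$. Let $g_i\colon X\dashrightarrow G^d$ be the map $j$ followed by the inclusion of the $i$-th factor. For every invariant form $\zeta$ on $G^d$ we have $\sum_i\alpha^ig_i^*\zeta=j^*\iota^*\zeta$. In particular, \eqref{eq:key} gives
\[
\eta=\sum_i\alpha^i\,g_i^*\vartheta .
\]
By Poincar\'e's reducibility theorem there is a homomorphism $e\colon J^d\to B$ whose restriction to $B$ is multiplication by an integer $M\ge1$. Since $H\to B$ is a torsor under a split torus, $e\circ\pi\circ g_i$ lifts to a rational map $h_i\colon X\dashrightarrow H$. The image of $d\pi\circ\iota$ lies in $\Lie B$, where $de$ is multiplication by $M$. So for every invariant form $\xi$ on $J^d$,
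\[
\sum_i\alpha^i\,h_i^*\pi^*\xi=j^*\iota^*\pi^*e^*\xi=M\sum_i\alpha^i\,g_i^*\pi^*\xi .
\]
Therefore $\sum_i\alpha^i(g_i^*\vartheta-M^{-1}h_i^*\vartheta)$ is quasi-logarithmic. It differs from $\eta$ by
\[
\frac1M\sum_i\alpha^i\,h_i^*\vartheta=\frac1{mM}\sum_i\alpha^i\dlog(\chi\circ h_i),
\]
which is logarithmic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
(i) Write the restriction of $\chi$ to $T^d$ as $(\chi_0,\ldots,\chi_{d-1})$. By \eqref{eq:key},
\[
\sum_i\alpha^i\dlog\chi_i=m\,\omega|_T .
\]
If the residues are rational, the right-hand side is a rational multiple of the logarithmic differential of a character. So $\chi_1,\ldots,\chi_{d-1}$ are trivial.

The map $\pr_0\colon H\to G$ is surjective, because $d\pr_0\circ\iota$ is the identity. Its kernel is an extension of a projective group by $T^{d-1}$, and $\chi$ is trivial on this torus. Hence some power $\chi^M$ is trivial on the kernel, and $\chi^M=\psi\circ\pr_0$ for a character $\psi$ of $G$. Now \eqref{eq:key} reads $mM\omega=\dlog\psi$. So $y=(\psi\circ j)^{1/(mM)}$ solves \eqref{eq:abel}.

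(ii) Let $A$ be a simple factor of $J$. The simple factors of the algebra $\End(A)\otimes\C$ correspond to the embeddings of the center of $\End(A)\otimes\Q$. Each embedding occurs in $H_1(A,\C)=\Lie A\oplus\overline{\Lie A}$ and, being real, already in $\Lie A$. So $\End(A)\otimes\C$ acts faithfully on $\Lie A$. It follows that $\operatorname{Hom}(J,A)\otimes\C$ injects into $\operatorname{Hom}(\Lie J,\Lie A)$.

If $B\ne J^d$, there is such an $A$ and a non-zero homomorphism $(\varphi_i)\colon J^d\to A$ vanishing on $B$. Then $\sum\alpha^id\varphi_i=0$, which contradicts this injectivity. So $H=G^d$, and $\chi=\prod_i\psi_i\circ\pr_i$ with characters $\psi_i$ of $G$. By \eqref{eq:key},
\[
\eta=\frac1m\sum_i\alpha^i\dlog(\psi_i\circ j).\qedhere
\]
\end{proof}

\begin{rem}\label{rem:quant}
The proof is quantitative. Let $X$ have genus $g$ and let $\eta$ have $s$ poles, which we take to be $K$-rational together with one further point. Then $G\times\Gm$ has dimension $n=g+\max(s,1)$, and Proposition~\ref{prop:key} only needs the exceptional set to have $\delta<1/(2nd)$. So if $\eta$ is not quasi-logarithmic, equation \eqref{eq:abel} is unsolvable for a proportion at least $1/(2n)$ of every Chebotarev set of $K$. This bound depends neither on $K$ nor on the height of $\eta$.
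\end{rem}

\section{Solvable Equations}\label{sec:solvable}
For Theorem~\ref{thm:solvable} it remains to treat the equation $y'=a$. Example~\ref{ex:second} shows that complex conjugation has to enter here.

\begin{prop}\label{prop:exact}
If $\eta$ is exact modulo all $\fp\in P_\tau\cup P_{\tau\rho}$ outside a negligible set, then $\eta$ is exact.
\end{prop}
\begin{proof}
The residues of $\eta$ vanish modulo infinitely many primes, so they are zero. Dividing the generalized Jacobian by its torus, we can write $\eta=j^*\omega$ with $\omega$ invariant on an extension $G$ of $J$ by a vector group. Put $V=H_1(G(\C),\Q)=H_1(J(\C),\Q)$, and let $f\colon V_\C\to\C$ be the period map of $\omega$. It suffices to show $f=0$, since a differential without periods is exact.

On $G\times\Ga$ consider $\widetilde\omega=\omega-dt$ and $\widetilde v=(v,\omega(v)\partial_t)$. Then $\widetilde\omega(\widetilde v)=0$ and $\widetilde\omega(\widetilde v^{[p]})=\omega(v^{[p]})$. Let $\sigma\in\{\tau,\tau\rho\}$. By Lemma~\ref{lem:translate} with $\epsilon=0$ and Proposition~\ref{prop:cheb}, all $\iota(\widetilde v)$ are tangent to a connected subgroup $N_\sigma$ on which $\widetilde\omega_\sigma$ vanishes.

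Let $B_\sigma$ be the image of $N_\sigma$ in $J^d$. The map $H_1(N_\sigma,\Q)\to H_1(B_\sigma,\Q)$ is surjective, and $dt$ has no periods. Hence
\begin{equation}\label{eq:periods}
\sum_i\beta_i^\sigma\,f\circ\pr_i=0\qquad\text{on }H_1(B_\sigma,\C)\subseteq V_\C^d.
\end{equation}
Let $V_\C=V^+\oplus\overline{V^+}$ be the Hodge decomposition, with $V^+\cong\Lie J\otimes_K\C$. Since $\Lie B_\sigma$ contains $\iota(\Lie J)$, the space $H_1(B_\sigma,\C)$ contains $(\alpha^iu)_i$ for all $u\in V^+$. This space is defined over $\Q$, so it is stable under all automorphisms of $\C$ acting on the coefficients. If $s$ is an automorphism extending $\sigma$, it therefore contains $(\sigma(\alpha)^is(u))_i$. By \eqref{eq:periods} and \eqref{eq:lagrange}, the form $f$ vanishes on $s(V^+)$.

Fix an extension $s$ of $\tau$. Its composition with complex conjugation extends $\tau\rho$. So $f$ vanishes on $s(V^+)$ and on $s(\overline{V^+})$, and these two spaces span $V_\C$.
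\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
Over the function field of a suitable finite cover $X$ of $\mathbb P^1$, the Galois group of $L$ becomes connected and solvable. By the Lie--Kolchin theorem, $Ly=0$ is equivalent over $\Qb(X)$ to a system $Y'=AY$ with $A$ upper triangular. Enlarge $K$ so that everything is defined over it. For almost all $\fp$, the vanishing of the $p$-curvature passes to this system and to its subquotients.

The differentials $A_{kk}\,dx$ have rational residues, because $L$ is Fuchsian with rational exponents. By Theorem~\ref{thm:classical}~(i), the equations $y'=A_{kk}y$ have algebraic solutions. After passing to a further cover, we may assume that $A$ is strictly upper triangular.

We show by induction on the size $r$ of $A$ that such a system has a basis of solutions over $\Qb(X)$. By the induction hypothesis we may assume that the upper left block of size $r-1$ is zero. The system then reads
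\[
y_k'=b_k\,y_r\quad(k<r),\qquad y_r'=0 .
\]
If its $p$-curvature vanishes, it has a rational solution modulo $\fp$ with $y_r\ne0$. Then $b_k\,dx=d(y_k/y_r)$ is exact modulo $\fp$. By Proposition~\ref{prop:exact}, each $b_k\,dx$ is exact in characteristic $0$, which completes the induction.
\end{proof}

Two questions remain open. Firstly, Remark~\ref{rem:quant} bounds the proportion of solvable primes away from $1$, but it does not show that these primes are rare.

\begin{prob}
If $a\,dx$ is not quasi-logarithmic, do the primes modulo which $y'=ay$ is solvable have density zero?
\end{prob}

Secondly, our method depends on the growth estimate \eqref{eq:growth} for the exponential map of a commutative group. It says nothing about equations whose Galois group has non-solvable identity component, and it does not prove Grothendieck's conjecture for them.

\end{document}
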